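\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[left=2.4cm,right=2.4cm,top=2.3cm,bottom=2.3cm]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bp}{\mathbf{p}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sys}{sys}

\title[Logarithmic stability of Gel'fand's inverse problem]{Logarithmic stability of Gel'fand's inverse problem\\ under Ricci curvature bounds}
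\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gel'fand's inverse problem concerns the recovery of a Riemannian manifold from its heat kernel on an open subset. Honda and Lu proved by compactness that the recovery is continuous among closed manifolds with bounded Ricci curvature, bounded diameter and a lower volume bound. We show that, in this whole class, an error $\delta$ in the data changes the manifold by at most $C|\log\delta|^{-\alpha}$ in the Gromov-Hausdorff distance, and that no bound better than $|\log\delta|^{-2}$ is possible. Earlier general estimates were double-logarithmic and required bounded geometry. The main tool is a version of Tataru's unique continuation theorem whose cost is polynomial in the distance to the boundary of the optimal domain.
\end{abstract}

\maketitle

\section{Introduction}

Under a lower Ricci curvature bound, the spectrum and the heat kernel of a closed manifold depend continuously on its geometry, by the work of Cheeger-Colding \cite{CC3} and Ding \cite{Ding}. Gel'fand's inverse problem goes in the opposite direction: one observes these data on a small open set and asks for the manifold. Let $B$ be an open ball in $M_1$, and suppose that a map $\psi:B\to M_2$ nearly preserves the heat kernels,
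\begin{equation}\label{eq:ratio}
1-\delta\le \frac{p_{M_2}(\psi(x),\psi(y),t)}{p_{M_1}(x,y,t)}\le 1+\delta,\qquad x,y\in B,\quad t\in[\delta,1].
\end{equation}
Honda and Lu \cite{HL} posed the following question.

\smallskip
{\bf Problem A.} {\it For closed $n$-manifolds with a common lower Ricci curvature bound and a common diameter bound, does \eqref{eq:ratio} with small $\delta$ force $\dist_{\rm GH}(M_1,M_2)$ to be small?}

\smallskip
They gave a positive answer \cite[Th.~1.1]{HL} in the class $\mathcal M(n,D,v)$ of closed connected smooth $n$-manifolds with
\[
|\mathrm{Ric}(M)|\le 1,\qquad \mathrm{diam}(M)\le D,\qquad \mathrm{Vol}(M)\ge v>0.
\]
The injectivity radius is not bounded below in this class, and limit spaces can be singular. Their proof passes to such limits and gives no modulus of continuity. Our main result determines the modulus, up to the value of an exponent.

\begin{theorem}\label{thm:main}
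For all $n\ge2$ and $D,v,r>0$ there exist $C,\alpha>0$ with the following property. Let $M_1,M_2\in\mathcal M(n,D,v)$, let $B\subset M_1$ be an open ball of radius $r$, and let $0<\delta\le1/2$. If a map $\psi:B\to M_2$ satisfies
\begin{equation}\label{eq:data}
|p_{M_2}(\psi(x),\psi(y),t)-p_{M_1}(x,y,t)|\le\delta,\qquad x,y\in B,\quad t\in[\tfrac12,1],
\end{equation}
then
\[
\dist_{\rm GH}(M_1,M_2)\le C|\log\delta|^{-\alpha}.
\]
Moreover, $\psi$ extends to a $C|\log\delta|^{-\alpha}$-Gromov-Hausdorff approximation $\Psi:M_1\to M_2$. Every $\varepsilon$-Gromov-Hausdorff approximation $\Psi'$ extending $\psi$ satisfies $\sup_{M_1}\dist(\Psi,\Psi')\le C(\varepsilon^\alpha+|\log\delta|^{-\alpha})$.
\end{theorem}

The map $\psi$ need not even be measurable. Condition \eqref{eq:ratio} implies \eqref{eq:data} with $C\delta$ in place of $\delta$, while \eqref{eq:data} involves no short-time data. The logarithm cannot be avoided, even under the stronger condition.

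\begin{theorem}\label{thm:sharp}
For every $n\ge2$ there exist $D,v,c>0$ such that, for all small $\delta>0$, there are $M_1,M_2\in\mathcal M(n,D,v)$ and a map $\psi$ on a ball of radius $1/4$ satisfying \eqref{eq:ratio} and \eqref{eq:data}, with $\dist_{\rm GH}(M_1,M_2)\ge c|\log\delta|^{-2}$.
\end{theorem}

For finite spectral data, the error decays like a power of the number of eigenfunctions used.

\begin{corollary}\label{cor:spectral}
Let $M_1,M_2,B,\delta$ be as in Theorem \ref{thm:main}, and let $(\lambda^i_j,\phi^i_j)_{j\ge0}$ be the ordered eigenvalues of $M_i$ with orthonormal eigenfunctions. Suppose that $J\ge1$ and that $\psi:B\to M_2$ satisfies $|\lambda_j^1-\lambda_j^2|+|\phi_j^1-\phi_j^2\circ\psi|\le\delta$ on $B$ for $0\le j\le J$. Then
\[
\dist_{\rm GH}(M_1,M_2)\le C\big(J^{-\alpha}+|\log\delta|^{-\alpha}\big),
\]
where $C,\alpha>0$ depend only on $n,D,v,r$.
\end{corollary}

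Uniqueness in Gel'fand's problem for smooth manifolds is due to Belishev and Kurylev \cite{BK}, together with Tataru's unique continuation theorem \cite{T95}. Continuity was proved under a lower bound on the injectivity radius in \cite{AKKLT}, for collapsing manifolds with bounded sectional curvature in \cite{KLLY}, and in $\mathcal M(n,D,v)$ in \cite{HL}. To our knowledge, the best quantitative estimates without special assumptions on the geodesics are those of Bosi-Kurylev-Lassas \cite{BKL}, Burago-Ivanov-Lassas-Lu \cite{BILL} and Lu \cite{L25}. They are double-logarithmic and concern manifolds of bounded geometry, so the rate in Theorem \ref{thm:main} is new in that setting as well. Theorem \ref{thm:sharp} is a Gromov-Hausdorff counterpart of the instability results \cite{Man,BLOS}.

The second logarithm in earlier work comes from unique continuation. The optimal estimate of Laurent and L\'eautaud \cite{LL} is logarithmic, but its constant deteriorates at distance $\epsilon$ from the boundary of the optimal domain. Even in Minkowski space, the bound of Filippas and Oksanen \cite{FO} for this constant is $\epsilon^{-C/\epsilon^4}$. In our Theorem \ref{thm:uc} the corresponding loss is a power of $\epsilon$, and it remains so up to distance $\epsilon$ from the almost singular set.

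We do not solve Problem A in general. The upper Ricci bound and the volume bound are needed for the results of Section \ref{sec:structure}. We also do not determine the best exponent $\alpha$, beyond showing that it cannot exceed $2$ in general.

Our proof is direct, and uses neither Tataru's theorem nor limit spaces. Section \ref{sec:prelim} contains the geometric input, based on the estimates of Cheeger and Naber \cite{CN13,CN15}. In Section \ref{sec:uc} we prove unique continuation for the heat flow in complex time. The passage from waves to Gaussian averages in time goes back to Robbiano \cite{Rob} and Tataru. Our weights are perturbations of those in the integral maximum principle \cite{Gr}, and correspond to the hyperboloids used in \cite{BILL,FO}. The new step is Lemma \ref{lem:step}, which improves a weighted bound by a fixed proportion at the cost of halving the range of the complex parameter. In Section \ref{sec:IP} we construct from the data an operator $L^2(M_1)\to L^2(M_2)$ and localize it by distance functions, in the spirit of the Boundary Control method \cite{BK}. Theorem \ref{thm:main} is proved in Section \ref{sec:stab}, and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}.

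\section{Manifolds with bounded Ricci curvature}\label{sec:prelim}

Throughout, $M\in\mathcal M(n,D,v)$. Unless stated otherwise, $C,c>0$ depend only on $n,D,v,r$ and may change from line to line. We write $|A|$ for the volume of $A$, $\|\cdot\|$ for the $L^2$ norm, and $\dist_x=\dist(x,\cdot)$. By the Bishop-Gromov inequality,
\begin{equation}\label{eq:vol}
cs^n\le|B_s(x)|\le Cs^n,\qquad 0<s\le1.
\end{equation}

\subsection{Heat kernel}
Let $P_t=e^{t\Delta}$ for $\re t>0$. The upper bound of \cite{LY} and the lower bound of \cite{CY,DM} give
\begin{equation}\label{eq:heat}
p(x,y,t)\le C(1+t^{-n/2})\quad(t>0),\qquad p(x,y,t)\ge ce^{-\dist(x,y)^2/4t}\quad(0<t\le1).
\end{equation}
Since $\mathrm{Ric}\ge-1$, the Bakry-\'Emery inequalities \cite[Th.~4.7.2]{BGL} hold:
\begin{equation}\label{eq:BE}
|\nabla P_tf|^2\le e^{2t}P_t|\nabla f|^2,\qquad (1-e^{-2t})|\nabla P_tf|^2\le P_t(f^2)-(P_tf)^2\le(e^{2t}-1)P_t|\nabla f|^2.
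\end{equation}
These estimates and the Laplacian comparison theorem imply, for $0<t\le1$,
\begin{equation}\label{eq:lip}
\Lip P_tf\le Ct^{-1/2}\|f\|_\infty,\qquad \Lip P_tf\le Ct^{-n}\|f\|,\qquad \|P_tf-f\|_\infty\le C\sqrt t\,\Lip f.
\end{equation}
For complex $t$, the eigenfunction expansion bounds both $|p(x,y,t)|$ and $\|P_t\|_{L^2\to L^\infty}$ by $C(1+(\re t)^{-n})$. We also need the following standard estimate; see \cite{CGT,CS}.

\begin{lemma}\label{lem:gauss}
If $\re k\ge1$, then $|p(x,y,1/4k)|\le C|k|^Ce^{-\dist(x,y)^2\re k}$.
\end{lemma}

\begin{proof}
Put $d=\dist(x,y)$. For $d\le2/|k|$ the preceding bound suffices. Otherwise take an even cut-off $\chi$ which is $0$ for $|s|\le d-2/|k|$ and $1$ for $|s|\ge d-1/|k|$, with $|\chi^{(j)}|\le C_j|k|^j$. We have
\begin{equation}\label{eq:transmute}
P_{1/4k}=\sqrt{k/\pi}\int_\R e^{-ks^2}\cos(s\sqrt{-\Delta})\di s.
\end{equation}
By finite speed of propagation, inserting $\chi(s)$ does not change the kernel at $(x,y)$. After $2n$ integrations by parts, the resulting spectral multiplier is at most $C|k|^C(1+\lambda_j)^{-n}e^{-d^2\re k}$ at the eigenvalue $\lambda_j$. Finally, $\sum_j(1+\lambda_j)^{-n}\phi_j(x)^2\le C$ by \eqref{eq:heat}.
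\end{proof}

Together with \eqref{eq:heat}, this gives Varadhan's formula with a rate:
\begin{equation}\label{eq:varadhan}
|4t\log p(x,y,t)+\dist(x,y)^2|\le Ct|\log t|,\qquad 0<t\le1/4.
\end{equation}

\begin{lemma}\label{lem:continuation}
Let $F$ be holomorphic for $\re t>0$, with $|F(t)|\le C(1+(\re t)^{-n})$. Suppose that $|F|\le\delta'\le1$ on $[\frac14,\frac12]$ or on $[\frac12,1]$. Then $|F(t)|\le Cs^{-n}(\delta')^{cs}$ whenever $0<s\le1/8$, $\re t\ge s$ and $|t|\le2$.
\end{lemma}

\begin{proof}
Apply the two-constants theorem in the half-plane $\re t>s/2$ slit along the interval. The harmonic measure of the slit at such a point $t$ is at least $cs$.
\end{proof}

\subsection{Structure theory}\label{sec:structure}
The harmonic radius $r_h(x)$ is the supremum of the $s\le1$ for which there is a harmonic chart $\Phi:\{|\xi|<s\}\to M$ with $\Phi(0)=x$ and $|g-g_{\rm Eucl}|+s|\partial g|\le10^{-3}$. Restricting charts to smaller balls shows that $r_h$ is $2$-Lipschitz. We use the following rescaled form of the volume estimate of Cheeger and Naber.

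\begin{theorem}[{\cite{CN13}, \cite[Sec.~1]{CN15}}]\label{thm:CN}
For $0<s\le R\le1$ and $x\in M$,
\[
|\{r_h\le s\}\cap B_R(x)|\le Cs^2R^{n-2}.
\]
In particular, $|\{r_h\le s\}|\le Cs^2$.
\end{theorem}

Let $I_\sigma(z,y)$ be the minimum of $\int_{\gamma\setminus B_\sigma(y)}r_h^{-1}\di s$ over the shortest paths $\gamma$ from $z$ to $y$. The next lemma is a one-point version of the segment inequality \cite{CC96}.

\begin{lemma}\label{lem:average}
For $y\in M$ and $0<\sigma\le1/2$, we have $\int_MI_\sigma(z,y)\di z\le C|\log\sigma|$.
\end{lemma}

\begin{proof}
The volume density $\mathcal J$ in polar coordinates at $y$ satisfies $\mathcal J(R)\le Ct^{1-n}\mathcal J(t)$ for $t\le R$, up to the cut locus. By Fubini's theorem, the integral is at most $C\int_{M\setminus B_\sigma(y)}r_h^{-1}\dist_y^{1-n}$. Theorem \ref{thm:CN} gives $\int_{B_R(y)}r_h^{-1}\le CR^{n-1}$, so each dyadic annulus contributes at most $C$.
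\end{proof}

The sectional curvature is not controlled even where $r_h$ is large. The following substitute is proved in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:smooth}
There is $c_0=c_0(n)\in(0,10^{-2}]$ with the following property. If $0<\eta<c_0$ and
\[
0<\rho\le c_0\min\{r_h(z),|\log\eta|^{-1/2}\},
\]
then $B_{100\rho}(z)$ carries a smooth metric $\tilde g$ with $|\tilde g-g|+\rho|\nabla\tilde g|\le\eta$ and $|\sec_{\tilde g}|\le10^{-4}\rho^{-2}$, whose injectivity radius is at least $20\rho$ on $B_{10\rho}(z)$.
\end{lemma}

The distance $\tilde\dist$ of $\tilde g$ satisfies $|\tilde\dist-\dist|\le\eta\dist$ on $B_{10\rho}(z)$. By Hessian comparison, the function $d=\tilde\dist(z,\cdot)$ satisfies, with respect to $g$,
\begin{equation}\label{eq:smoothdist}
\big||\nabla d|^2-1\big|+\rho\big|\nabla|\nabla d|^2\big|\le C(n)\eta,\qquad|\Hess d|\le C(n)/\rho\qquad\text{on }\{\rho/4\le d\le3\rho\}.
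\end{equation}

We will move along geodesics in steps $s_{j+1}=s_j+\rho(\gamma(s_j))$, where $\rho>0$ is $2c_0$-Lipschitz. Consecutive step lengths then differ by at most ten percent, and the number of steps is at most $2\int\rho^{-1}\di s$ over the part of $\gamma$ that is traversed.

\subsection{Quantitative non-branching}
The injectivity of the local distance representation, used in \cite[Sec.~5]{HL}, has the following effective form.

\begin{proposition}\label{prop:bisector}
For every $\vartheta>0$ there are $C_\vartheta,c_\vartheta>0$ such that, for $x,x'\in M$ and $\epsilon>0$,
\[
\big|\{|\dist_x-\dist_{x'}|\le\epsilon\}\big|\ge\vartheta\quad\Longrightarrow\quad\dist(x,x')\le C_\vartheta\,\epsilon^{c_\vartheta}.
\]
\end{proposition}

\begin{proof}
Let $a$ be large, let $\sigma$ be small in terms of $a$ and $\vartheta$, and put $\eta=\sigma^a$. It suffices to derive a contradiction from $\dist(x,x')\ge\sigma$ and $|Z|\ge\vartheta$, where $Z=\{|F|\le\eta\}$ and $F=\dist_x-\dist_{x'}$. The constants below do not depend on $a$.

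By Lemma \ref{lem:average}, there is $Z'\subset Z$ of volume at least $\vartheta/2$, disjoint from the cut locus of $x$, on which $I_{\sigma/8}(\cdot,x)\le C_\vartheta|\log\sigma|$. Polar coordinates at $x$ show that some shortest path from $x$ meets $Z'$ in a set of length at least $c_\vartheta$. Hence there are a unit speed shortest path $\gamma$ from some $z\in Z'$ to $x$ and a time $s_0\ge c_\vartheta/2$ with $\gamma(s_0)\in Z$. The function
\[
e(s)=F(z)-F(\gamma(s))=s+\dist_{x'}(\gamma(s))-\dist_{x'}(z)
\]
is nonnegative and nondecreasing, and $e(s_0)\le2\eta$. In particular, $\dist_{x'}\ge\dist_x-\eta$ on $\gamma$.

Starting at $s_0$, take steps with $\rho=c_0\min\{r_h,\dist_x,|\log\eta|^{-1/2}\}$ until the first index $J$ with $\dist_x(\gamma(s_J))\le\sigma/4$. Then $e(s_J)\ge\sigma/2-\eta$. Also $J\le C_\vartheta|\log\sigma|$, provided $|\log\sigma|\ge a$.

Fix $j<J$. Write $o=\gamma(s_j)$, $\rho=\rho(o)$ and $o_\pm=\gamma(s_j\pm\rho)$. Let $o'$ be the point at distance $2\rho$ from $o$ on a shortest path to $x'$. Then
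\[
\dist(o_-,o)+\dist(o,o_+)-\dist(o_-,o_+)=0,\qquad\dist(o_-,o)+\dist(o,o')-\dist(o_-,o')\le e(s_j).
\]
Passing to the metric $\tilde g$ of Lemma \ref{lem:smooth} changes these excesses by at most $C\eta\rho$. By Rauch comparison, a $\tilde g$-hinge at $o$ with sides in $[\rho/2,3\rho]$ and angle $\pi-\phi$ has excess at least $c\rho\phi^2$. The directions from $o$ to $o_+$ and to $o'$ are therefore both nearly opposite to the direction to $o_-$. The angle $\phi$ between them satisfies $\rho\phi^2\le C(e(s_j)+\eta\rho)$. A second comparison gives $\dist(o_+,o')\le\rho+C\rho(\phi^2+\eta)$, and so
\[
e(s_{j+1})-e(s_j)=\rho+\dist_{x'}(o_+)-\dist_{x'}(o)\le\dist(o_+,o')-\rho\le C(e(s_j)+\eta).
\]
Thus $e(s_J)\le C^{J+1}\eta\le\sigma^{a-C_\vartheta}$, which is a contradiction for large $a$.
\end{proof}

\section{Unique continuation with polynomial cost}\label{sec:uc}

For $f\in L^2(M)$ and $\re k>0$, put $u(k)=P_{1/4k}f$. This function is holomorphic in $k$, and
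\begin{equation}\label{eq:u}
\|u(k)\|\le\|f\|,\qquad\Delta u+4k^2\partial_ku=0.
\end{equation}
By \eqref{eq:transmute}, a bound $|u(k)|\le e^{-T^2\re k}$ on a set is a quantitative way of saying that the wave $\cos(s\sqrt{-\Delta})f$ vanishes there for $|s|<T$.

\begin{definition}
Given $A\ge1$ and $0<\epsilon<1/2$, we call $z$ \emph{good for} $y$ if $r_h(z)\ge\epsilon$, $r_h(y)\ge\epsilon$ and $I_{\epsilon/4}(z,y)\le A|\log\epsilon|$.
\end{definition}

\begin{theorem}\label{thm:uc}
For every $A\ge1$ there are $q\ge5$ and $\epsilon_0>0$, depending also on $n,D,v$, such that the following holds for $\epsilon<\epsilon_0$. Let $z$ be good for $y$, let $T=\dist(z,y)+\epsilon$, and let $\|f\|\le1$. Suppose that
\begin{equation}\label{eq:uc-hyp}
|P_{1/4k}f|\le e^{-T^2\re k}\quad\text{on }B_\epsilon(z),\qquad\text{whenever }\re k\ge1,\ |k|\le\epsilon^{-2q}.
\end{equation}
Then $|P_tf(y)|\le e^{-1/\epsilon}$ for all $t\in[\epsilon^q,2\epsilon^q]$.
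\end{theorem}

We begin with the local step. Write $\Pi_\tau=\{k\in\mathbb C:\re k>0,\ |k|<\tau\}$.

\begin{lemma}\label{lem:step}
For every $L\ge1$ there are $\kappa\in(0,1)$ and $\tau_0$, depending only on $n$ and $L$, with the following property. Let $\Omega\subset M$ be open, let $\Theta\in C^\infty(\Omega;\R)$, and put $E=|\nabla\Theta|^2-4\Theta$. Suppose that $b,\ell,G>0$ satisfy $\ell\le G$, $b\le G\ell$ and
\begin{equation}\label{eq:weight}
|\nabla\Theta|\le LG,\qquad|\Hess\Theta|\le\frac{LG}{\ell},\qquad\frac{Gb}{L\ell}\le E\le\frac{LGb}{\ell},\qquad|\nabla E|\le\frac{LGb}{\ell^2}.
\end{equation}
Let $\chi,\zeta\in C_c^\infty(\Omega;[0,1])$ with $\zeta=1$ on $\supp\nabla\chi$. Let $\tau\ge\tau_0$ be such that $1/b$, $1/\ell$, $G$, $|\nabla\chi|$, $|\Delta\chi|$ and $|\nabla\zeta|$ are at most $\sqrt\tau$. If $w(k)=e^{k\Theta}u(k)$ satisfies
\[
\|w(k)\|_{L^2(\Omega)}\le1,\qquad\|w(k)\|_{L^2(\supp\zeta)}\le e^{-b\re k}\qquad(k\in\Pi_{2\tau}),
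\]
then $\|\chi w(k)\|\le e^{-\kappa b\re k}$ for all $k\in\Pi_\tau$.
\end{lemma}

\begin{proof}
In this proof, constants depend only on $n$ and $L$. Put $H=G/\ell\ge1$, so that $E$ is comparable to $Hb\le G^2$. Put $\beta=\kappa_1b$, where the small constant $\kappa_1$ is chosen in Step 4. The constants $C$ do not depend on $\kappa_1$, and $\tau_0$ is chosen last. Note that $b\tau\ge\sqrt\tau$.

\smallskip
{\bf Step 1}: {\it The conjugated equation.}
Let $X=\langle\nabla\Theta,\nabla\,\cdot\,\rangle$ and $\mathcal A=2X+\Delta\Theta$. The operator $\mathcal A$ is skew-symmetric on $C_c^\infty(\Omega)$. By \eqref{eq:u},
\begin{equation}\label{eq:w}
\Delta w-k\mathcal Aw+k^2Ew+4k^2\partial_kw=0.
\end{equation}
On the disc $\mathbb D=\{|k-\tau|\le\tau/2\}$, Cauchy's estimate bounds the $L^2(\supp\zeta)$ norms of $w$ and $\partial_kw$ by $e^{-b\tau/4}$. Testing \eqref{eq:w} with $\zeta^2\bar w$ then gives $\|\zeta\nabla w\|\le\tau^Ce^{-b\tau/4}$. Hence $W=\chi w$ satisfies
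\begin{equation}\label{eq:W}
\|\Delta W-k\mathcal AW+k^2EW+4k^2\partial_kW\|\le\tau^Ce^{-b\tau/4},\qquad k\in\mathbb D.
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\|W(k)\|\le e^{-\beta\tau/32}\qquad\text{for }|k-\tau|\le\tau/8.
\end{equation}
This implies the lemma. Indeed, $\log\|W\|$ is subharmonic and nonpositive on $\Pi_{2\tau}$. By scaling and Hopf's lemma, the harmonic measure of the disc in \eqref{eq:claim}, relative to $\Pi_{2\tau}$, is at least $c\re k/\tau$ at $k\in\Pi_\tau$.

\smallskip
{\bf Step 2}: {\it If \eqref{eq:claim} fails, there is a slowly varying approximate solution.}
Suppose that it fails, and let $k_0$ maximize $\log\|W(k)\|-\beta|k-\tau|^2/\tau$ on $\mathbb D$. The maximum exceeds $-\beta\tau/16$. Since $\|W\|\le1$, it follows that $|k_0-\tau|<\tau/4$ and $\|W(k_0)\|\ge e^{-\beta\tau/16}$. Define
\[
\mu=\frac{2\beta\,\overline{(k_0-\tau)}}{\tau},\qquad Z(k)=\frac{e^{-\mu(k-k_0)}W(k)}{\|W(k_0)\|},\qquad R=\sqrt{\tau/\beta}.
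\]
Then $|\mu|\le\beta/2$, and $R\le\tau/8$ for large $\tau_0$. We have $\|Z(k_0)\|=1$, and maximality gives $\|Z(k)\|\le e^{|k-k_0|^2/R^2}$ on $\mathbb D$. By Cauchy's estimate,
\begin{equation}\label{eq:slow}
\|Z(k)\|\le e,\qquad\|\partial_kZ(k)\|\le e^4/R\qquad\text{for }|k-k_0|\le R.
\end{equation}
For these $k$, \eqref{eq:W} yields
\begin{equation}\label{eq:Z}
\Delta Z-k\mathcal AZ+k^2(E+4\mu)Z=Q,\qquad\|Q\|\le C\tau^2/R+\tau^Ce^{-b\tau/8}\le C\tau^{3/2}b^{1/2}.
\end{equation}

\smallskip
{\bf Step 3}: {\it A commutator estimate.}
Restrict $k$ further to the ray from $0$ through $k_0$. On this ray $\nu=4\re(k\mu)/\re k$ is constant, and $|\nu|\le4\beta$. Consider the symmetric operator
\[
S=S_k=\Delta+|k|^2(E+\nu).
\]
After division by $k$, equation \eqref{eq:Z} reads
\begin{equation}\label{eq:SZ}
k^{-1}SZ-\mathcal AZ+iVZ=k^{-1}Q,
\end{equation}
where $V$ is $2(\operatorname{Im}k)E$ plus a real constant. Note that $\re k^{-1}\ge c/\tau$. Pairing \eqref{eq:SZ} with $Z$ and taking real parts gives $|\langle SZ,Z\rangle|\le C\|Q\|$. Hence $\|\nabla Z\|^2\le C\tau^2Hb$.

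Next we pair \eqref{eq:SZ} with $SZ$. Integration by parts gives
\begin{align*}
2\re\langle XZ,\Delta Z\rangle&=\int\big(\Delta\Theta\,|\nabla Z|^2-2\Hess\Theta(\nabla Z,\nabla\bar Z)\big),\\
2\re\langle XZ,|k|^2(E+\nu)Z\rangle&=-|k|^2\int\operatorname{div}\big((E+\nu)\nabla\Theta\big)|Z|^2,\\
|\re\langle iVZ,SZ\rangle|&\le\sup|\nabla V|\,\|Z\|\,\|\nabla Z\|.
\end{align*}
By \eqref{eq:weight}, each of these is at most $C\tau^2H^2b$ in absolute value. For the last one we used $\sqrt{Hb}/\ell\le H$. The remaining terms, coming from $(\Delta\Theta)Z$ and $Q/k$, are at most $C(H+\sqrt{\tau b})\|SZ\|$. Therefore
\[
\|SZ\|^2\le C\tau^3H^2b+C\tau(H+\sqrt{\tau b})\|SZ\|.
\]
Since $H\ge1$ and $b\tau\ge1$, we obtain
\begin{equation}\label{eq:quasi}
\|S_kZ(k)\|\le C\tau^{3/2}Hb^{1/2}.
\end{equation}

\smallskip
{\bf Step 4}: {\it Conclusion.}
Take $k_1$ on the ray with $|k_1|=|k_0|+c_1R$, and write $Z_j=Z(k_j)$. Assume $\kappa_1\le1/(8L)$, so that $Hb/(2L)\le E+\nu\le2LHb$. By \eqref{eq:slow}, we can fix $c_1=c_1(L)\in(0,1)$ so that $\re\langle(E+\nu)Z_1,Z_0\rangle\ge Hb/(4L)$. As $\Delta$ is symmetric,
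\[
(|k_1|^2-|k_0|^2)\langle(E+\nu)Z_1,Z_0\rangle=\langle S_{k_1}Z_1,Z_0\rangle-\langle Z_1,S_{k_0}Z_0\rangle.
\]
With \eqref{eq:quasi}, this gives $\tau RHb\le C\tau^{3/2}Hb^{1/2}$, that is, $b\le C\beta$. This is false for small $\kappa_1$, which proves \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uc}]
Put $T_*=D+1$ and $\eta=\epsilon^a$. We choose first $a$, then $q$, then $\epsilon_0$. Constants $C_A$ may depend on $A$, but not on $a$ or $q$.

\smallskip
{\bf Step 1}: {\it A chain of weights.}
Let $\gamma$ be a shortest path from $z$ to $y$ realizing $I_{\epsilon/4}(z,y)$. Starting at $z_0=z$, take steps along $\gamma$ with
\[
\rho=c_0\min\{r_h,\ \epsilon+\dist_z,\ \epsilon+\dist_y,\ |\log\eta|^{-1/2}\}.
\]
This produces points $z_j$ and radii $\rho_j=\rho(z_j)$. Stop at the first index $J$ with $\dist(z_J,y)\le\rho_J$. Since $r_h\ge\epsilon/2$ on $B_{\epsilon/4}(y)$, for small $\epsilon$ we have
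\[
J\le C\big(A|\log\epsilon|+\sqrt{a|\log\epsilon|}\big)\le C_A|\log\epsilon|,\qquad\rho_0=c_0\epsilon,\qquad\rho_j\ge\epsilon^{C_A}.
\]
Let $d_j$ be the smoothed distance from $z_j$ given by Lemma \ref{lem:smooth}, and put $T_j=\epsilon+\dist(z_j,y)\ge100\rho_j$. On $U_j=\{d_j<3\rho_j\}$ define
\[
\theta_j=T_j-d_j\in[T_j/2,T_j],\qquad b_{j,m}=\frac{\lambda_{j,m}\,\rho_j}{3\rho_j-d_j},\qquad\lambda_{j,m}=3T_*^2\,12^j(1-\kappa')^m.
\]
Here $\kappa'=\kappa'(n)\in(0,1/2)$ is fixed in Step 2. Note that $b_{j,m}\ge\lambda_{j,m}/3$ on $U_j$, and that $b_{j,m}\le\lambda_{j,m}$ where $d_j\le2\rho_j$.

Let $m_*$ be the least $m$ with $\lambda_{J,m}\le\epsilon^2/8$. Then $m_*\le C_A|\log\epsilon|$, and $\lambda_{j,m}\ge\epsilon^{C_A}$ for $m\le m_*$. We can therefore fix $a$ so that $\eta\le\epsilon\min\{1,\lambda_{j,m}\}$ for all $j\le J$ and $m\le m_*$. Put $\tau_m=2^{-m}\epsilon^{-2q}$, with $q$ so large that $\tau_{m_*}\ge\epsilon^{-q}$.

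\smallskip
{\bf Step 2}: {\it For all $j\le J$ and $m\le m_*$,}
\begin{equation}\label{eq:induction}
\big\|e^{k(\theta_j^2-b_{j,m})}u(k)\big\|_{L^2(U_j)}\le\epsilon^{-m-1},\qquad k\in\Pi_{\tau_m}.
\end{equation}
For $m=0$ we have $\theta_j^2-b_{j,0}\le0$, and \eqref{eq:u} suffices. For $j=0$ we have $U_0\subset B_\epsilon(z)$ and $\theta_0\le T$. We then use \eqref{eq:uc-hyp} if $\re k\ge1$, and \eqref{eq:u} otherwise.

Assume \eqref{eq:induction} at level $m<m_*$ for all $j$, and fix $j\ge1$. We cover $U_j$ by at most $C_A|\log\epsilon|$ sets, and bound the norm at level $m+1$ by $\epsilon^{-m-1}$ on each of them. This completes the induction when $\epsilon$ is small.

On the set $\{d_j\le\rho_j/2\}$, the triangle inequality gives $d_{j-1}\le\rho_{j-1}+d_j+C\eta\rho_j\le2\rho_{j-1}$. Hence
\[
\theta_{j-1}^2-b_{j-1,m}\ge\theta_j^2-C\eta-\lambda_{j-1,m}\ge\theta_j^2-2\lambda_{j-1,m}\ge\theta_j^2-b_{j,m+1},
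\]
and the bound follows from \eqref{eq:induction} for $(j-1,m)$. On the set $\{b_{j,m}\ge2T_*^2\}$ we have $\theta_j^2-b_{j,m+1}\le0$, and \eqref{eq:u} suffices.

For the remaining region, drop the index $j$ from $d,\rho,\theta$. Regard $b_{j,m}$ as a function of $d$, and denote derivatives in $d$ by primes. Let $d_*\ge\rho/2$ be such that $b_*=b_{j,m}(d_*)<2T_*^2$, and put $\ell=(3\rho-d_*)/10$. Then $\epsilon^{C_A}\le\ell\le\rho/4$. At most $C_A|\log\epsilon|$ shells $\{|d-d_*|\le\ell/4\}$ of this kind cover the region.

Fix a smooth $\omega:\R\to[0,1]$ with $\omega=0$ on $[-\frac14,\frac14]$, $\omega=1$ outside $(-\frac12,\frac12)$ and $|\omega'|\le8$. On $\Omega=\{|d-d_*|<\ell\}$ set
\[
b=\frac{b_*}{200},\qquad\hat b=b_{j,m}+b\,\omega\Big(\frac{d-d_*}{\ell}\Big),\qquad\Theta=\theta^2-\hat b,\qquad G=T_j+\frac b\ell.
\]
Since $b_{j,m}'\ge b_*/(13\ell)$ on $\Omega$, both $\hat b$ and $\ell\hat b'$ are comparable to $b$, and $|\hat b''|\le Cb/\ell^2$. We compute
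\[
\nabla\Theta=-(2\theta+\hat b')\nabla d,\qquad E=4\theta\hat b'+(\hat b')^2+4\hat b+(2\theta+\hat b')^2(|\nabla d|^2-1).
\]
The sum of the first three terms of $E$ is comparable to $Gb/\ell$, and its derivative $(4\theta+2\hat b')\hat b''$ is $O(Gb/\ell^2)$. By \eqref{eq:smoothdist}, the last term is $O(\eta G^2)$ and its gradient is $O(\eta G^2/\ell)$. These are negligible, because $b/\ell\ge\lambda_{j,m}/2$ and the choice of $a$ give $\eta G\le C\epsilon b/\ell$. Also $|\Hess\Theta|\le CG/\ell$ by \eqref{eq:smoothdist}. Thus \eqref{eq:weight} holds with $L=L(n)$.

Choose $\chi$ and $\zeta$ as functions of $(d-d_*)/\ell$, with $\chi=1$ where $|d-d_*|\le0.6\ell$ and $\supp\zeta\subset\{|d-d_*|>\ell/2\}$. We have $\Theta\le\theta^2-b_{j,m}$ on $\Omega$, and $\Theta=\theta^2-b_{j,m}-b$ on $\supp\zeta$. The quantities which must not exceed $\sqrt\tau$ in Lemma \ref{lem:step} are at most $\epsilon^{-C_A}$. So, for large $q$, the lemma applies to $\epsilon^{m+1}f$ with $\tau=\tau_{m+1}$. On the shell $\{|d-d_*|\le\ell/4\}$ we have $b_{j,m}\le2b_*$. With $\kappa'=\kappa/400$, it follows that
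\[
\Theta+\kappa b\ge\theta^2-(1-\kappa')b_{j,m}=\theta^2-b_{j,m+1}
\]
on this shell. This is the required bound.

\smallskip
{\bf Step 3}: {\it Conclusion.}
On $B_{\rho_J/2}(y)$ we have $d_J\le2\rho_J$, and so $\theta_J^2-b_{J,m_*}\ge\epsilon^2/8$. For $t\in[\epsilon^q,2\epsilon^q]$, we may take $k=1/4t$ in \eqref{eq:induction}. Since $q\ge5$,
\[
\|P_tf\|_{L^2(B_{\rho_J/2}(y))}\le\exp\big(C_A|\log\epsilon|^2-\epsilon^{2-q}/64\big)\le\exp(-\epsilon^{-2}).
\]
By \eqref{eq:lip}, $P_tf$ is $C\epsilon^{-qn}$-Lipschitz. The pointwise bound now follows from \eqref{eq:vol}.
\end{proof}

\section{Inverse problem for the heat kernel}\label{sec:IP}

In this section and the next, we assume the hypotheses of Theorem \ref{thm:main}. We may assume that $r\le1$ and that $\delta$ is small. We write $P_t$ for the heat flow on either manifold, and $\bp_{x,t}$ for the heat kernel $p(x,\cdot,t)$ on the manifold containing $x$.

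\begin{lemma}\label{lem:U}
There is a real linear operator $U:L^2(M_1)\to L^2(M_2)$ with $\|U\|\le1$ such that, for $z\in B$ and $w=\psi(z)$,
\begin{equation}\label{eq:matched}
\|U\bp_{z,t}-\bp_{w,t}\|+\|U^*\bp_{w,t}-\bp_{z,t}\|\le C\delta^c,\qquad t\in[\tfrac14,\tfrac12].
\end{equation}
\end{lemma}

\begin{proof}
Choose a $\delta^{1/(2n+2)}$-net $(z_l,t_l)_{l\le N}$ in $B\times[\frac14,\frac12]$ with $N\le C\delta^{-1/2}$. Define $S_i:\R^N\to L^2(M_i)$ by $S_1e_l=\bp_{z_l,t_l}$ and $S_2e_l=\bp_{\psi(z_l),t_l}$. Since $\langle\bp_{x,t},\bp_{x',t'}\rangle=p(x,x',t+t')$, \eqref{eq:data} gives $\|S_1^*S_1-S_2^*S_2\|\le N\delta$. By \cite[Th.~X.1.1]{Bh}, the square roots $|S_1|,|S_2|$ of these matrices differ by at most $(N\delta)^{1/2}\le C\delta^{1/4}$.

Take polar decompositions $S_i=V_i|S_i|$ and put $U=V_2V_1^*$. Then $US_1=V_2|S_1|$ and $U^*S_2=V_1|S_2|$, which proves \eqref{eq:matched} on the net. The map $(x,t)\mapsto\bp_{x,t}\in L^2$ is $C$-Lipschitz for $t\in[\frac14,\frac12]$. Moreover, \eqref{eq:data} gives
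\[
\|\bp_{\psi(z),t}-\bp_{\psi(z'),t'}\|^2\le\|\bp_{z,t}-\bp_{z',t'}\|^2+4\delta.
\]
The estimate therefore extends to all $(z,t)$.
\end{proof}

Call $(z,w)\in M_1\times M_2$ \emph{matched} if \eqref{eq:matched} holds. We will enlarge $C$ and decrease $c$ in this definition once, after Lemma \ref{lem:onto}. For a matched pair, duality and Lemma \ref{lem:continuation} give
\begin{equation}\label{eq:transfer}
|P_tUf(w)-P_tf(z)|\le Cs^{-n}\delta^{cs}\|f\|,\qquad0<s\le\tfrac18,\quad\re t\ge s,\quad|t|\le2.
\end{equation}
The same holds for $U^*$, with the two manifolds exchanged.

For two matched pairs $(z,w)$ and $(z',w')$, taking inner products in \eqref{eq:matched} shows that $p(z,z',t)$ and $p(w,w',t)$ differ by at most $C\delta^c$ for $t\in[\frac12,1]$. By Lemma \ref{lem:continuation} and \eqref{eq:heat}, their ratio lies in $[\frac12,2]$ at $t=|\log\delta|^{-1/3}$. Then \eqref{eq:varadhan} yields
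\begin{equation}\label{eq:distortion}
|\dist(z,z')-\dist(w,w')|\le|\log\delta|^{-1/7}.
\end{equation}

To apply Theorem \ref{thm:uc} on $M_2$, we need data on a whole ball there.

\begin{lemma}\label{lem:onto}
There are balls $B'\subset B$ and $B_{2r_0}(w_0)\subset M_2$, with $r_0\ge c$, and a $C$-Lipschitz map $\tilde\psi:B'\to M_2$ such that
\[
\dist(\tilde\psi,\psi)\le C\delta^c\quad\text{on }B',\qquad\tilde\psi(B')\supset B_{2r_0}(w_0).
\]
Moreover, $r_h\ge c$ on both balls, and the $c$-neighborhood of $B'$ lies in $B$.
\end{lemma}

\begin{proof}
For a small constant $s\le r/4$, take a maximal $10s$-separated set in the ball concentric with $B$ of radius $r/2$. It has at least $cs^{-n}$ points, and its image under $\psi$ is $9s$-separated by \eqref{eq:distortion}. If $r_h(x)\le s$, then $r_h\le3s$ on $B_s(x)$. By Theorem \ref{thm:CN}, at most $Cs^{2-n}$ points of either set have $r_h\le s$. We can thus fix $s$ and find $z_0$ such that $r_h>s$ at both $z_0$ and $w_0=\psi(z_0)$. Let $\Phi_1,\Phi_2$ be harmonic charts on $\{|\xi|<s\}$ centered at these points.

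Multiply $\Phi_2^{-1}$ by a cut-off to obtain $\varphi:M_2\to\R^n$ with $\varphi\circ\Phi_2(\xi)=\xi$ for $|\xi|<s/2$ and $|\varphi|+|\Delta\varphi|\le C$. By \eqref{eq:lip},
\[
\Lip(P_t\varphi-\varphi)\le\int_0^t\Lip(P_{t'}\Delta\varphi)\di t'\le C\sqrt t.
\]
Fix a small constant $t_0$ such that $\Xi=(P_{t_0}\varphi)\circ\Phi_2$ differs from the identity on $\{|\xi|<s/2\}$ by a $\frac15$-Lipschitz map. Then $\Xi$ is bi-Lipschitz, and its image contains the ball of radius $2s/5$ about $\Xi(0)$.

Put $B'=B_{s/10}(z_0)$ and $F=P_{t_0}U^*\varphi$. The map $F$ is $C$-Lipschitz. For $z\in B'$, \eqref{eq:distortion} gives $\psi(z)=\Phi_2(\xi)$ with $|\xi|\le s/5$, and \eqref{eq:transfer} gives $|F(z)-\Xi(\xi)|\le C\delta^c$. Hence $\tilde\psi=\Phi_2\circ\Xi^{-1}\circ F$ is well defined on $B'$, is $C$-Lipschitz, and is $C\delta^c$-close to $\psi$.

Finally, consider $\mathsf f=\Phi_2^{-1}\circ\tilde\psi\circ\Phi_1$ on $\{|\xi|\le s/12\}$. By \eqref{eq:distortion}, $|\mathsf f(\xi)-\mathsf f(\xi')|\ge s/20$ whenever $|\xi-\xi'|=s/12$. The homotopy
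\[
\mathsf f\Big(\frac{\xi}{1+t}\Big)-\mathsf f\Big(\frac{-t\xi}{1+t}\Big),\qquad0\le t\le1,
\]
therefore does not vanish on the boundary sphere. It joins $\mathsf f-\mathsf f(0)$ to an odd map, whose degree is nonzero by Borsuk's theorem. So the image of $\mathsf f$ contains the open ball of radius $s/20$ about $\mathsf f(0)=O(\delta^c)$, and we may take $r_0=s/50$.
\end{proof}

After adjusting the constants in \eqref{eq:matched}, the pairs $(z,\tilde\psi(z))$ are also matched. For each $w\in B_{2r_0}(w_0)$, choose $\hat w\in B'$ with $\tilde\psi(\hat w)=w$.

We now fix the parameters. For small $\epsilon$, put $W=B_{r_0}(w_0)$ and $\cR_i=\{r_h\ge\epsilon\}\subset M_i$. For $x\in\cR_1$ and $y\in\cR_2$, define
\[
W_x=\{w\in W:\hat w\text{ is good for }x\},\qquad W_y=\{w\in W:w\text{ is good for }y\}.
\]
By Lemma \ref{lem:average} and the Lipschitz bound for $\tilde\psi$, the complements of these sets in $W$ have outer volume at most $C/A$. Fix $A$, independently of $\epsilon$, so that this is at most $|W|/10$. Take $q$ from Theorem \ref{thm:uc}, and set
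\begin{equation}\label{eq:parameters}
\epsilon=|\log\delta|^{-1/(7q)},\qquad t_\epsilon=\epsilon^q.
\end{equation}
The right side of \eqref{eq:distortion} is then at most $\epsilon$. If $k$ is as in \eqref{eq:uc-hyp}, then $\re(1/4k)\ge\epsilon^{4q}/4$, and the error in \eqref{eq:transfer} is at most $\exp(-c\epsilon^{-3q})\|f\|$. Hence, for matched $(z,w)$, for such $k$, and for $0\le t\le1$,
\begin{equation}\label{eq:transfer2}
|P_{t+1/4k}Uf(w)-P_{t+1/4k}f(z)|\le e^{-(D+1)^2\re k}\|f\|.
\end{equation}

Let $\cK=P_{t_\epsilon}UP_{t_\epsilon}$, and let $K(y,x)=\langle U\bp_{x,t_\epsilon},\bp_{y,t_\epsilon}\rangle$ be its kernel. Define a closed relation by
\[
x\sim y\quad\Longleftrightarrow\quad x\in\cR_1,\quad y\in\cR_2,\quad|K(y,x)|\ge\epsilon.
\]

\begin{proposition}\label{prop:local}
The following statements hold, as do their analogues with $M_1,M_2$ exchanged and $U$ replaced by $U^*$.
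\begin{enumerate}
\item For $y\in\cR_2$, $0\le t\le1$ and $\|f\|\le1$,
\[
|P_{t_\epsilon}(P_tU-UP_t)f(y)|+|\cK1(y)-1|\le Ce^{-1/\epsilon}.
\]
\item If $x\sim y$, then $|\dist(x,\hat w)-\dist(y,w)|\le4\epsilon$ for all $w\in W_x\cap W_y$.
\item If $x\sim y$ and $x'\sim y$, then $\dist(x,x')\le\sigma$, where $\sigma=\epsilon^c$ and $c\le1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Pick $w\in W_y$, and let $w'\in B_\epsilon(w)$. By \eqref{eq:transfer2}, both $P_{1/4k}P_tUf(w')$ and $P_{1/4k}UP_tf(w')$ are within $e^{-(D+1)^2\re k}$ of $P_{t+1/4k}f(\hat w')$. So Theorem \ref{thm:uc} applies to $\frac12(P_tU-UP_t)f$. Since $P_t1=1$, it also applies to a constant multiple of $U1-1$. For the analogue on $M_1$, use the ball $B_\epsilon(\hat w)\subset B$ with $w\in W_x$. Each of its points is matched with its image under $\psi$.

(2) Suppose that $\dist(x,\hat w)>\dist(y,w)+4\epsilon$, and put $T=\dist(y,w)+\epsilon$. Let $f$ be supported in $B_\epsilon(x)$, with $\|f\|\le1$. For $w'\in B_\epsilon(w)$ we have $\dist(\hat w',\hat w)\le2\epsilon$, so $\hat w'$ is at distance at least $T$ from $\supp f$. Lemma \ref{lem:gauss} and \eqref{eq:transfer2} give
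\[
|P_{1/4k}Uf(w')|\le\epsilon^{-C}e^{-T^2\re k}.
\]
Theorem \ref{thm:uc} yields $|P_{2t_\epsilon}Uf(y)|\le\epsilon^{-C}e^{-1/\epsilon}$. By (1) with $t=t_\epsilon$, the same bound holds for $\cK f(y)$. Thus $\|K(y,\cdot)\|_{L^2(B_\epsilon(x))}\le\epsilon^{-C}e^{-1/\epsilon}$. As $K(y,\cdot)$ is $\epsilon^{-C}$-Lipschitz, we get $|K(y,x)|<\epsilon$, a contradiction. The opposite inequality is excluded by the same argument for $U^*$, since $\psi$ maps $B_\epsilon(\hat w)$ into the $2\epsilon$-neighborhood of $w$.

(3) Let $Z=\{|\dist_x-\dist_{x'}|\le8\epsilon\}$. By (2), $\tilde\psi(Z\cap B')$ contains $W_x\cap W_{x'}\cap W_y$, which has outer volume at least $|W|/2$. Since $\tilde\psi$ is $C$-Lipschitz, $|Z|\ge c$, and Proposition \ref{prop:bisector} applies. For the analogue on $M_2$, apply that proposition directly on $W_x\cap W_y\cap W_{y'}$.
\end{proof}

\section{Stability of Gel'fand's inverse problem under bounded Ricci curvature}\label{sec:stab}

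It remains to show that the relation $\sim$ nearly preserves distances. For a continuous function $\varphi\ge0$ on $M_1$, define
\[
\varphi^\flat(y)=\min\{\varphi(x):x\sim y\},
\]
with $\varphi^\flat(y)=0$ if there is no such $x$. This is a Borel function on $M_2$, and $(\varphi^2)^\flat=(\varphi^\flat)^2$.

\begin{lemma}\label{lem:flat}
\leavevmode
\begin{enumerate}
\item If $X'\subset M_1$ is measurable, the set of $y\in M_2$ related to no point of $X'$ has outer volume at most $C(\epsilon+|M_1\setminus X'|^{1/2})$.
\item If $\varphi\ge0$ and $\|\varphi\|_\infty+\Lip\varphi\le C$, then $\|P_t\varphi^\flat-(P_t\varphi)^\flat\|_{L^1}\le C\sqrt\sigma$ for $0\le t\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cK_0$ be the operator with kernel $K(y,x)1_{x\sim y}$. It differs from $1_{\cR_2}\cK1_{\cR_1}$ by at most $C\epsilon$ in operator norm, so $\|\cK_0\|\le2$. Theorem \ref{thm:CN} gives $|M_i\setminus\cR_i|\le C\epsilon^2$. By the Cauchy-Schwarz inequality and Proposition \ref{prop:local}(1), for bounded $\varphi$,
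\begin{equation}\label{eq:L1}
\|\cK_0\varphi-\cK\varphi\|_{L^1}+\|P_t\cK\varphi-\cK P_t\varphi\|_{L^1}\le C\epsilon\|\varphi\|_\infty,\qquad\|\cK_01-1\|_{L^1}\le C\epsilon.
\end{equation}
In particular, $\|\cK_01_{X'}-1\|_{L^1}\le C(\epsilon+|M_1\setminus X'|^{1/2})$. The function $\cK_01_{X'}$ vanishes on the set in (1), which proves that statement.

For (2), Proposition \ref{prop:local}(3) gives $0\le\varphi(x)-\varphi^\flat(y)\le C\sigma$ whenever $x\sim y$. Hence
\[
\cK_0\varphi(y)-\varphi^\flat(y)\,\cK_01(y)=\int_{\varphi^\flat(y)}^{\varphi^\flat(y)+C\sigma}\cK_01_{\{\varphi>s\}}(y)\di s.
\]
By the Cauchy-Schwarz inequality in $s$,
\[
\|\cK_0\varphi-\varphi^\flat\cK_01\|^2\le C\sigma\int_0^{\max\varphi}\|\cK_01_{\{\varphi>s\}}\|^2\di s\le C\sigma.
\]
With \eqref{eq:L1}, this gives $\|\cK\varphi-\varphi^\flat\|_{L^1}\le C\sqrt\sigma$. The same estimate applies to $P_t\varphi$, by \eqref{eq:BE}. Now use \eqref{eq:L1} and the fact that $P_t$ contracts $L^1$.
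\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $t=\sigma^{1/(n+4)}$ and $\omega=t^{1/(4n+2)}$. By \eqref{eq:parameters}, both are positive powers of $1/|\log\delta|$.

\smallskip
{\bf Step 1}: {\it For $a\in M_1$, the function $u=(\dist_a)^\flat$ satisfies}
\begin{equation}\label{eq:almostlip}
\Lip P_{2t}u\le1+Ct,\qquad\|P_{2t}u-u\|_{L^1}\le C\sqrt t.
\end{equation}
Write $\varphi=\dist_a$. Lemma \ref{lem:flat}(2), applied to $\varphi$ and $\varphi^2$, gives
\[
P_t(u^2)-(P_tu)^2=(P_t\varphi^2)^\flat-\big((P_t\varphi)^\flat\big)^2+\mathsf e,\qquad\|\mathsf e\|_{L^1}\le C\sqrt\sigma.
\]
Given $y$, choose $x\sim y$ minimizing $P_t\varphi$, if there is one. Then \eqref{eq:BE} on $M_1$, evaluated at $x$, shows that the right side is at most $e^{2t}-1+|\mathsf e|$ at $y$. The same bound is trivial if there is no such $x$. Next, \eqref{eq:BE} on $M_2$ gives $|\nabla P_tu|^2\le e^{2t}+C|\mathsf e|/t$. Applying $P_t$ once more and using \eqref{eq:heat}, we obtain
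\[
|\nabla P_{2t}u|^2\le e^{4t}+Ct^{-1-n/2}\sqrt\sigma\le1+Ct.
\]
The second estimate in \eqref{eq:almostlip} follows from Lemma \ref{lem:flat}(2) and $\|P_{2t}\varphi-\varphi\|_\infty\le C\sqrt t$.

\smallskip
{\bf Step 2}: {\it The Gromov-Hausdorff estimate.}
Take an $\omega$-net $\{a_l\}$ in $M_1$ with at most $C\omega^{-n}$ points, and put $u_l=(\dist_{a_l})^\flat$. Let $Y'\subset M_2$ be the set where $|P_{2t}u_l-u_l|\le\omega$ for all $l$. By \eqref{eq:almostlip},
\[
|M_2\setminus Y'|\le C\omega^{-n-1}\sqrt t=C\omega^n.
\]
Suppose that $x\sim y$ and $x'\sim y'$, with $y,y'\in Y'$. Choosing $a_l$ within $\omega$ of $x$, we get
\[
\dist(x,x')\le u_l(y')-u_l(y)+\sigma+2\omega\le\dist(y,y')+C\omega.
\]
By symmetry, there is $X'\subset M_1$ with $|M_1\setminus X'|\le C\omega^n$ such that $\dist(y,y')\le\dist(x,x')+C\omega$ whenever $x\sim y$, $x'\sim y'$ and $x,x'\in X'$.

The relation $\mathcal C=\{(x,y)\in X'\times Y':x\sim y\}$ therefore has distortion at most $C\omega$. By Lemma \ref{lem:flat}(1) and its symmetric version, each projection of $\mathcal C$ omits a set of outer volume at most $C\omega^{n/2}$. By \eqref{eq:vol}, both projections are $C\sqrt\omega$-dense. For $z\in M_1$, choose $(x,y)\in\mathcal C$ with $\dist(x,z)\le C\sqrt\omega$, and put $\Psi_0(z)=y$. Then $\Psi_0$ is a $C\sqrt\omega$-Gromov-Hausdorff approximation, and $\dist_{\rm GH}(M_1,M_2)\le C\sqrt\omega$.

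\smallskip
{\bf Step 3}: {\it Extension and almost uniqueness.}
Let $z\in B$, with $(x,y)$ as above. For $w\in W_x\cap W_y$, Proposition \ref{prop:local}(2) and \eqref{eq:distortion} show that $\dist(y,w)$ and $\dist(\psi(z),w)$ are both within $C\sqrt\omega$ of $\dist(z,\hat w)$. Proposition \ref{prop:bisector} gives $\dist(\Psi_0(z),\psi(z))\le C\omega^c$. So the map $\Psi$ which equals $\psi$ on $B$ and $\Psi_0$ elsewhere is a $C\omega^c$-approximation.

Let $\Psi'$ be an $\varepsilon$-approximation extending $\psi$, and let $x\in M_1$. For every $w\in W$ we have $\dist(w,\psi(\hat w))\le C\delta^c$. Hence $\dist(\Psi(x),w)$ and $\dist(\Psi'(x),w)$ are both within $\varepsilon+C\omega^c$ of $\dist(x,\hat w)$. Proposition \ref{prop:bisector} gives $\dist(\Psi(x),\Psi'(x))\le C(\varepsilon+\omega^c)^c$. The theorem follows on taking $\alpha$ small enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spectral}]
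By \eqref{eq:heat}, $\lambda^i_j\ge cj^{2/n}-C$ and $\|\phi^i_j\|_\infty\le C(1+\lambda^i_j)^{n/4}$. For $t\in[\frac12,1]$, the terms with $j\le J$ in the two heat kernel expansions thus differ by at most $C\delta$ in total. The tails are at most $Ce^{-cJ^{2/n}}$. Apply Theorem \ref{thm:main} with error $C(\delta+e^{-cJ^{2/n}})$, and decrease $\alpha$. If this error exceeds $1/2$, the claim is trivial.
\end{proof}

\section{Optimality of the logarithmic rate}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Fix a nonzero $\chi\in C_c^\infty((-1,1);[0,1])$, a small constant $\kappa>0$, and a large integer $m$. On $(\R/8\mathbb Z)\times(\R/4\pi\mathbb Z)^{n-1}$, consider
\[
g_\pm=(1+a_\pm)(\di x_1^2+\di x_2^2)+\sum_{j\ge3}\di x_j^2,\qquad a_\pm=\frac{\kappa}{m^2}\big(\chi(x_1)\pm\chi(x_1-4)\big)\cos(mx_2).
\]
The sectional curvatures are $O(\kappa)$, so both manifolds lie in a class $\mathcal M(n,D,v)$ independent of $m$. Let $B$ be the ball of radius $1/4$ about the origin, and let $\psi$ be the identity.

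\smallskip
{\bf Step 1}: {\it The heat kernels satisfy $|p_-/p_+-1|\le Ce^{-m/10}$ on $B\times B\times(0,1]$.}
The flat factor cancels in the ratio, so let $n=2$. Define a Fourier multiplier $\mathcal F$ in $x_2$ by
\[
\mathcal Fe^{i\xi x_2}=(-1)^{\lfloor\xi/m+1/2\rfloor}e^{i\xi x_2}.
\]
It is the identity for $|\xi|<m/2$, and it anticommutes with multiplication by $\cos(mx_2)$. Fix $x\in B$, and put $u=p_+(x,\cdot,t)$. Then $u$ solves the heat equation of $g_-$ for $-3<x_1<3$, and $\mathcal Fu$ solves it for $1<x_1<7$.

For $1<x_1<3$ the metric is flat. There the Fourier coefficients $u_\xi$ solve $\partial_tu_\xi=(\partial_1^2-\xi^2)u_\xi$, vanish at $t=0$, and are bounded by $C$ for $t\le1$, by Lemma \ref{lem:gauss}. The maximum principle gives
\[
|u_\xi|\le C\cosh(\xi(x_1-2))/\cosh\xi.
\]
By interior estimates and summation over $|\xi|\ge m/2$, both $(\mathcal F-1)u$ and its $x_1$-derivative are $O(e^{-m/5})$ for $|x_1-2|\le1/4$. The same holds for $|x_1-6|\le1/4$.

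Take a cut-off $\zeta(x_1)$ which is $0$ for $|x_1|\le7/4$ and $1$ for $|x_1-4|\le7/4$. Then $u+\zeta(\mathcal F-1)u$ solves the heat equation of $g_-$ with a source of size $O(e^{-m/5})$, and it has the same initial datum as $p_-(x,\cdot,t)$. Hence $|p_+-p_-|\le Ce^{-m/5}$ on $B\times B\times(0,1]$.

The two metrics agree on $\{|x_1|\le2\}$. Lemma \ref{lem:gauss} and the maximum principle on this set give the second bound $|p_+-p_-|\le Ce^{-1/(2t)}$. Take the geometric mean of the two bounds, and divide by $p_+\ge ce^{-1/(4t)}$. This proves Step 1.

\smallskip
{\bf Step 2}: {\it The Gromov-Hausdorff distance is at least $cm^{-2}$.}
Let $\sys$ denote the length of a shortest noncontractible loop. An $x_1$-circle on which $\cos(mx_2)=-1$ shows that
\[
\sys(g_+)\le8-\kappa m^{-2}\textstyle\int\chi.
\]
A noncontractible loop of $g_-$-length at most $8$ has Euclidean length at most $8+C\kappa m^{-2}$. It therefore winds once around the $x_1$-circle, and $x_2$ oscillates along it by at most $C\sqrt\kappa/m$. So $\cos(mx_2)$ is constant along the loop up to $C\sqrt\kappa$. Since $\chi(x_1)-\chi(x_1-4)$ has mean zero, the integral of $a_-$ along the loop is $O(\kappa^{3/2}m^{-2})$. Thus $\sys(g_-)\ge8-C\kappa^{3/2}m^{-2}$. Fixing $\kappa$ small, we get $\sys(g_-)-\sys(g_+)\ge cm^{-2}$.

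Suppose that the Gromov-Hausdorff distance is less than a small number $\varepsilon$. A shortest noncontractible loop of $g_+$ is an isometrically embedded circle, of length close to $8$. Transfer eight equally spaced points on it to the other manifold, changing distances by at most $2\varepsilon$, and join consecutive points by shortest paths. In the lift to $\R^n$, each of the eight displacements has length close to $1$, and consecutive displacements add up to a vector of length close to $2$. They are thus nearly parallel, and the lift is not closed. Hence $\sys(g_-)\le\sys(g_+)+16\varepsilon$, which proves Step 2.

The theorem follows by taking $m=\lceil10|\log\delta|+C\rceil$.
\end{proof}

\appendix
\section{Smoothing in harmonic coordinates}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:smooth}]
Constants here depend only on $n$. Rescale lengths by $1/s$, where $s=\frac12\min\{r_h(z),|\log\eta|^{-1/2}\}$. We obtain a harmonic chart on the unit ball, in which $|\mathrm{Ric}|\le s^2$ and
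\[
g^{ab}\partial_a\partial_bg_{ij}=-2R_{ij}+Q_{ij}(g,\partial g),
\]
with $Q_{ij}$ quadratic in $\partial g$. Interior estimates bound $g$ in $W^{2,4n}$, and hence in $C^{1,3/4}$, on $\{|\xi|<3/4\}$. Let $\tilde g$ be the mollification of $g$ at scale $\eta^2$. Then $\|\tilde g-g\|_{C^1}\le C\eta^{3/2}$ on $\{|\xi|\le1/2\}$.

Fix $|\xi_0|\le1/2$, and put $L_0=g^{ab}(\xi_0)\partial_a\partial_b$. Subtract from $g_{ij}$ a quadratic polynomial with bounded coefficients to obtain a function $u$ with
\[
L_0u=-2R_{ij}+F,\qquad F=Q_{ij}-Q_{ij}(\xi_0)+(g^{ab}(\xi_0)-g^{ab})\partial_a\partial_bg_{ij}.
\]
The bounds above give $\int_{|\xi-\xi_0|<t}|F|\le Ct^{n+3/4}$ for $t\le1/4$. Cut $u$ off at distance between $1/8$ and $1/4$ from $\xi_0$, and represent the result by the fundamental solution of $L_0$. The second derivatives of the mollified fundamental solution are bounded by $C(\eta^2+|\xi|)^{-n}$. Hence
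\[
|\partial^2\tilde g(\xi_0)|\le C+C\int_{|\xi-\xi_0|<1/4}\frac{s^2+|F|}{(\eta^2+|\xi-\xi_0|)^n}\di\xi\le C(1+s^2|\log\eta|)\le C.
\]
So $\tilde g$ has bounded curvature on $\{|\xi|\le1/2\}$, where it is uniformly equivalent to the Euclidean metric. By \cite{CGT}, its injectivity radius is at least $c$ on $\{|\xi|\le1/4\}$. Scaling back and taking $c_0$ small proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKKLT} M.~Anderson, A.~Katsuda, Y.~Kurylev, M.~Lassas, M.~Taylor, \emph{Boundary regularity for the Ricci equation, geometric convergence, and Gel'fand's inverse boundary problem}, Invent. Math. 158 (2004).

\bibitem{BGL} D.~Bakry, I.~Gentil, M.~Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem{BK} M.~Belishev, Y.~Kurylev, \emph{To the reconstruction of a Riemannian manifold via its spectral data (BC-method)}, Comm. Partial Differential Equations 17 (1992).

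\bibitem{Bh} R.~Bhatia, \emph{Matrix analysis}, Springer, 1997.

\bibitem{BKL} R.~Bosi, Y.~Kurylev, M.~Lassas, \emph{Reconstruction and stability in Gel'fand's inverse interior spectral problem}, Anal. PDE 15 (2022).

\bibitem{BILL} D.~Burago, S.~Ivanov, M.~Lassas, J.~Lu, \emph{Quantitative stability of Gel'fand's inverse boundary problem}, arXiv:2012.04435.

\bibitem{BLOS} L.~Busch, M.~Lassas, L.~Oksanen, M.~Salo, \emph{On exponential instability of an inverse problem for the wave equation}, arXiv:2506.23559.

\bibitem{CC96} J.~Cheeger, T.~H.~Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).

\bibitem{CC3} J.~Cheeger, T.~H.~Colding, \emph{On the structure of spaces with Ricci curvature bounded below. III}, J. Differential Geom. 54 (2000).

\bibitem{CGT} J.~Cheeger, M.~Gromov, M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).

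\bibitem{CN13} J.~Cheeger, A.~Naber, \emph{Lower bounds on Ricci curvature and quantitative behavior of singular sets}, Invent. Math. 191 (2013).

\bibitem{CN15} J.~Cheeger, A.~Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).

\bibitem{CY} J.~Cheeger, S.-T.~Yau, \emph{A lower bound for the heat kernel}, Comm. Pure Appl. Math. 34 (1981).

\bibitem{CS} T.~Coulhon, A.~Sikora, \emph{Gaussian heat kernel upper bounds via the Phragm\'en-Lindel\"of theorem}, Proc. London Math. Soc. 96 (2008).

\bibitem{DM} E.~B.~Davies, N.~Mandouvalos, \emph{Heat kernel bounds on hyperbolic space and Kleinian groups}, Proc. London Math. Soc. 57 (1988).

\bibitem{Ding} Y.~Ding, \emph{Heat kernels and Green's functions on limit spaces}, Comm. Anal. Geom. 10 (2002).

\bibitem{FO} S.~Filippas, L.~Oksanen, \emph{On the blowup of quantitative unique continuation estimates for waves and applications to stability estimates}, arXiv:2502.13040.

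\bibitem{Gr} A.~Grigor'yan, \emph{Integral maximum principle and its applications}, Proc. Roy. Soc. Edinburgh Sect. A 124 (1994).

\bibitem{HL} S.~Honda, J.~Lu, \emph{Gel'fand's inverse problem under Ricci curvature bounds}, arXiv:2602.14527.

\bibitem{KLLY} Y.~Kurylev, M.~Lassas, J.~Lu, T.~Yamaguchi, \emph{Inverse spectral problems for collapsing manifolds I: Uniqueness and stability}, arXiv:1209.5875.

\bibitem{LL} C.~Laurent, M.~L\'eautaud, \emph{Quantitative unique continuation for operators with partially analytic coefficients. Application to approximate control for waves}, J. Eur. Math. Soc. 21 (2019).

\bibitem{LY} P.~Li, S.-T.~Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).

\bibitem{L25} J.~Lu, \emph{Stability of Gel'fand's inverse interior spectral problem for Schr\"odinger operators}, arXiv:2507.15560.

\bibitem{Man} N.~Mandache, \emph{Exponential instability in an inverse problem for the Schr\"odinger equation}, Inverse Problems 17 (2001).

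\bibitem{Rob} L.~Robbiano, \emph{Th\'eor\`eme d'unicit\'e adapt\'e au contr\^ole des solutions des probl\`emes hyperboliques}, Comm. Partial Differential Equations 16 (1991).

\bibitem{T95} D.~Tataru, \emph{Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem}, Comm. Partial Differential Equations 20 (1995).

\end{thebibliography}

\end{document}
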